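\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amssymb,parskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{qn}[thm]{Question}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}

\begin{document}
\title{\Large\bf The $(t-1)$-chromatic Ramsey number for monotone paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Colour the edges of a complete graph on $N$ ordered vertices with $t$ colours. How long a monotone path missing one of the colours must appear? This ordered form of a problem of Erd\H{o}s, Hajnal and Rado was raised by Loh in 2015. We prove that there is always such a path on at least $N^{1-1/t}$ vertices, which is best possible for every $t$. The case $t=3$ confirms the conjecture that a $2$-increasing sequence of triples from $\{1,\dots,n\}$ has at most $n^{3/2}$ terms. We deduce that for $t\ge5$ every $t$-coloured tournament on $N$ vertices has a directed path on $N^{1-1/(t-3)-o(1)}$ vertices which misses a colour.
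\end{abstract}

\section{Introduction}

Ramsey's theorem guarantees a monochromatic copy of any fixed graph in a large enough $t$-coloured complete graph. In 1965 Erd\H{o}s, Hajnal and Rado \cite{EHR} asked what changes if the copy only has to miss one of the $t$ colours. The number of vertices needed to force such a copy of $H$ is the \emph{$(t-1)$-chromatic Ramsey number} $R^t_{t-1}(H)$. We refer to \cite{CFHMSV} for its history and for the case of cliques. For the path $P_\ell$ on $\ell$ vertices, Buci\'c and Khamseh \cite{BK} proved that
\[
R^t_{t-1}(P_\ell)=\ell+\left\lfloor\frac{\ell-2}{2^t-2}\right\rfloor .
\]

The problem becomes much harder when the vertices are ordered and the path has to be monotone, or equivalently when we look for a directed path in a transitive tournament. Let $\vec R^{\,t}_{t-1}(P_\ell)$ be the least $N$ such that every $t$-colouring of the complete graph on $\{1,\dots,N\}$ has a monotone path on $\ell$ vertices which misses a colour. For $t=2$ the answer is $(\ell-1)^2+1$, by the theorem of Erd\H{o}s and Szekeres \cite{ES}. In other words, there is always a monochromatic monotone path on $N^{1/2}$ vertices.

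Loh \cite{Loh} asked what happens for $t=3$. Merging two colours still gives $N^{1/2}$, while a product colouring shows that one cannot expect more than $N^{2/3}$. Loh observed that the question is equivalent to the following one. Call a sequence of triples from $\{1,\dots,n\}$ \emph{$2$-increasing} if each triple is larger than every earlier one in at least two coordinates. How long can such a sequence be? The two bounds above become $n^2$ and $n^{3/2}$, and it has been conjectured that $n^{3/2}$ is the truth (see \cite{GL}). Loh improved the upper bound to $o(n^2)$ using the triangle removal lemma, and Gowers and Long \cite{GL} obtained $n^{2-\eps}$ for a small absolute constant $\eps>0$. Wagner \cite{Wagner} showed that the product colouring is optimal among colourings without a rainbow triangle, and further special cases appear in \cite{TWY}.

For general $t$ the product colouring gives $N^{1-1/t}$. Answering a question of Gowers and Long, Fox, Sudakov and Wigderson \cite{FSW} found a colour-avoiding path on $c_tN^{1-O(1/\sqrt{\log t})}$ vertices, and did so in an arbitrary tournament. As far as we know, the right exponent had not been determined for any $t\ge3$. We show that the product colouring is optimal for every number of colours.

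\begin{thm}\label{main}
Let $t\ge2$. Every $t$-colouring of the complete graph on $\{1,\dots,N\}$ has a monotone path on at least $N^{1-1/t}$ vertices which misses a colour. Moreover, for every $\ell\ge1$,
\[
\left\lfloor \ell^{1/(t-1)}\right\rfloor^t+1\;\le\;\vec R^{\,t}_{t-1}(P_{\ell+1})\;\le\;\ell^{\,t/(t-1)}+1 .
\]
\end{thm}

The two bounds coincide when $\ell$ is a $(t-1)$-th power, and for fixed $t$ their ratio tends to $1$ as $\ell\to\infty$. We prove a stronger statement, which is asymmetric in the colours and allows weights on the vertices. The weights let us pass to arbitrary tournaments.

\begin{thm}\label{tour}
Let $t\ge5$ and $N\ge2$. Every $t$-colouring of a tournament on $N$ vertices has a directed path which misses a colour and has at least
\[
\frac{N^{1-1/(t-3)}}{25000\,t^6(\log_2N)^2}
\]
vertices.
\end{thm}

So the optimal exponent over all tournaments is $1-1/t-O(1/t^2)$.

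The proof of Theorem \ref{main} starts from a continuous version of the problem due to Gowers and Long \cite{GL}, in which tuples are replaced by boxes in the unit cube. They studied optimal configurations of boxes through first-order variations. Our new ingredient is to compare the second variation with the number of ways in which a configuration can move. A combinatorial argument shows that $N$ boxes have at least $(t-1)(N-1)$ degrees of freedom. A trace inequality shows that an optimal counterexample would have fewer.

\section{Preliminaries}

We write $[N]=\{1,\dots,N\}$ and use $[t]$ as the set of colours. A path $x_1x_2\dots x_k$ in the complete graph on $[N]$ is \emph{monotone} if $x_1<\dots<x_k$. It is \emph{$j$-avoiding} if none of its edges has colour $j$. The \emph{order} of a path is its number of vertices. If the vertices carry weights, the \emph{weight} of a path is the total weight of its vertices.

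Consider a sequence of boxes
\[
B_x=[a^1_x,b^1_x]\times\dots\times[a^t_x,b^t_x]\subseteq[0,1]^t,\qquad x\in[N],
\]
where sides of length zero are allowed. For $x<y$, we say that the pair $(x,y)$ \emph{fails in direction $j$} if $a^j_y<b^j_x$. The sequence is \emph{admissible} if every pair fails in at most one direction. The usual labelling argument turns colourings into admissible sequences.

\begin{lem}\label{boxes}
Take a $t$-colouring of the complete graph on $[N]$ and weights $m_1,\dots,m_N>0$. Let $L_j$ be the largest weight of a $j$-avoiding monotone path. Then there is an admissible sequence in which $B_x$ has side length $m_x/L_j$ in direction $j$.
\end{lem}
{\it Proof.} Define $b^j_x$ so that $L_jb^j_x$ is the largest weight of a $j$-avoiding monotone path ending at $x$, and put $a^j_x=b^j_x-m_x/L_j$. Then $0\le a^j_x<b^j_x\le1$. If $x<y$ and $xy$ does not have colour $j$, any such path ending at $x$ extends to $y$, so $b^j_x\le a^j_y$. Hence $(x,y)$ can only fail in the direction given by its colour. $\hfill\square$

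We will bound the number of degrees of freedom using the next lemma.

\begin{lem}\label{trace}
Let $V_1,\dots,V_t$ be subspaces of an $N$-dimensional real inner product space, let $e$ be a unit vector, and let $\alpha>0$ and $\eta\ge0$. Suppose that for all choices of $f_j\in V_j$ we have
\[
\alpha\,\|f_1+\dots+f_t\|^2\le\|f_1\|^2+\dots+\|f_t\|^2\qquad\text{and}\qquad|\langle f_j,e\rangle|\le\eta\|f_j\| .
\]
Then $\dim V_1+\dots+\dim V_t\le(N-1)/\alpha+t\eta^2$.
\end{lem}
{\it Proof.} Let $Q_j$ be the orthogonal projection onto $V_j$, and let $Q=Q_1+\dots+Q_t$. Taking $f_j=Q_jg$ in the first assumption gives $\alpha\|Qg\|^2\le\langle g,Qg\rangle$ for every $g$. So all eigenvalues of $Q$ lie in $[0,1/\alpha]$. The second assumption gives $\|Q_je\|\le\eta$, so $\langle e,Qe\rangle\le t\eta^2$. The trace of $Q$ equals $\sum_j\dim V_j$, and we obtain the bound by computing it in an orthonormal basis containing $e$. $\hfill\square$

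The last lemma will allow us to rule out accidental coincidences between endpoints.

\begin{lem}\label{generic}
Let $F$ be a smooth function on an open set $\Omega\subseteq\mathbb R^d$, and let $\cA'\subsetneq\cA$ be affine subspaces. For almost every $\eps\in\mathbb R^d$, the restriction of $z\mapsto F(z)+\eps\cdot z$ to $\cA\cap\Omega$ has no critical point in $\cA'$.
\end{lem}
{\it Proof.} Let $\pi$ be the orthogonal projection onto the linear subspace $D$ parallel to $\cA$. A point $z\in\cA\cap\Omega$ is critical exactly when $\pi(\eps)=-\pi(\nabla F(z))$. As $z$ ranges over $\cA'\cap\Omega$, the right-hand side ranges over a smooth image of a set of dimension less than $\dim D$. This image has measure zero in $D$, so its preimage under $\pi$ has measure zero in $\mathbb R^d$. $\hfill\square$

\section{Proof of the main result}

The aim of this section is the following asymmetric and weighted form of Theorem \ref{main}.

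\begin{thm}\label{asym}
Let $t\ge2$. Take a $t$-colouring of the complete graph on $[N]$ and weights $m_1,\dots,m_N>0$, and let $L_j$ be the largest weight of a $j$-avoiding monotone path. Then
\[
\sum_{x=1}^Nm_x^{\,t/(t-1)}\le(L_1L_2\cdots L_t)^{1/(t-1)} .
\]
\end{thm}

With all weights equal to $1$ this reads $L_1\cdots L_t\ge N^{t-1}$. It gives the first statement of Theorem \ref{main} and the upper bound on the Ramsey number. We first recall the known construction which shows that it is sharp.

\subsection{The lower bound}

\begin{pro}\label{lower}
Let $N=k_1\cdots k_t$, where $k_1,\dots,k_t$ are positive integers. There is a $t$-colouring of the complete graph on $[N]$ with the following property. For each $S\subseteq[t]$, every monotone path using only colours from $S$ has order at most $\prod_{j\in S}k_j$.
\end{pro}
{\bf Proof.} Identify $[N]$ with $[k_1]\times\dots\times[k_t]$, ordered lexicographically, and colour each edge by the first coordinate in which its ends differ. Along an edge with colour in $S$, the vector formed by the coordinates in $S$ strictly increases in the lexicographic order. This vector takes only $\prod_{j\in S}k_j$ values. $\hfill\Box$

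With unit weights this colouring has $L_j\le N/k_j$, so equality holds in Theorem \ref{asym}. Choosing $k_j=\lfloor\ell^{1/(t-1)}\rfloor$ for all $j$ gives the lower bound in Theorem \ref{main}.

\subsection{The upper bound}

By Lemma \ref{boxes}, Theorem \ref{asym} is a consequence of the following inequality.

\begin{thm}\label{upper}
Let $t\ge2$. Every admissible sequence of boxes $B_1,\dots,B_N$ in $[0,1]^t$ satisfies
\[
\sum_{x=1}^N\operatorname{vol}(B_x)^{1/(t-1)}\le1 .
\]
\end{thm}

Applied to the cells of a grid, this also shows that a sequence in $[n]^t$ in which each term is larger than every earlier one in at least $t-1$ coordinates has at most $n^{t/(t-1)}$ terms.

{\bf Proof.} By continuity it is enough to prove the inequality with any fixed exponent $\alpha>1/(t-1)$ in place of $1/(t-1)$. We identify a sequence of $N$ boxes with its vector of endpoints $z=(a^j_x,b^j_x)\in\mathbb R^{2tN}$. The admissible sequences form a compact set $\cZ_N$. Put
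\[
F(z)=\sum_{x=1}^N\operatorname{vol}(B_x)^\alpha .
\]
Suppose that $M=\max_{\cZ_N}F>1$ for some $N$, and take the least such $N$. Clearly $N\ge2$.

A box of volume zero can be deleted without changing $F$, so by the minimality of $N$ every sequence containing one has $F\le1$. By compactness there is therefore $\delta>0$ such that, whenever $z\in\cZ_N$ and $F(z)\ge(1+M)/2$, all sides of all boxes have length at least $\delta$.

Consider the finitely many affine subspaces of $\mathbb R^{2tN}$ defined by systems of equations of the forms
\begin{equation}\label{forms}
b^j_x=a^j_y,\qquad a^j_x=0,\qquad b^j_x=1 .
\end{equation}
The function $F$ is smooth on the open set where all side lengths are positive. Choose $\eps\in\mathbb R^{2tN}$ so that the conclusion of Lemma \ref{generic} holds on this set for every pair $\cA'\subsetneq\cA$ of these subspaces. We may take $|\eps|$ as small as we like in terms of $t,N,\alpha,M$ and $\delta$.

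From now on, $z$ is a point of $\cZ_N$ at which $F_\eps(z)=F(z)+\eps\cdot z$ is maximal. Since $\eps$ is small, $F(z)\ge(1+M)/2$. Writing $\ell^j_x=b^j_x-a^j_x$ and $w_x=\operatorname{vol}(B_x)^\alpha$, we thus have
\[
\delta\le\ell^j_x\le1\qquad\text{and}\qquad w_x\ge\delta^{t\alpha}.
\]

Call a pair $(x,y)$ with $x<y$ a \emph{$j$-contact} if $b^j_x=a^j_y$ and $(x,y)$ fails in some direction, which is necessarily different from $j$. These are the pairs which may not start to overlap in direction $j$. Let $\cA$ be the affine subspace defined by the equation $b^j_x=a^j_y$ for every $j$-contact $(x,y)$ and every $j$, together with those equations $a^j_x=0$ and $b^j_x=1$ which hold at $z$. Each equation involves just one direction, so
\[
\cA=z+D_1\oplus\dots\oplus D_t ,
\]
where $D_j$ is a linear space of displacements of the endpoints in direction $j$. For $d\in D_j$ we write $d(a_x)$ and $d(b_x)$ for the displacements of $a^j_x$ and $b^j_x$.

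\begin{clm}\label{local}
The point $z$ is a local maximum of $F_\eps$ on $\cA$. Moreover, for all $j$ and $y$, either $a^j_y=0$ or there is a $j$-contact $(x,y)$.
\end{clm}
{\it Proof of Claim \ref{local}.} Let $d\in D_j$ be small. We first check that $z+d\in\cZ_N$. The side lengths stay positive and the boxes stay in the cube. A pair which fails in a direction other than $j$ is either a $j$-contact or satisfies $b^j_x<a^j_y$, so it does not start to fail in direction $j$. Every other pair can fail only in direction $j$. Thus $z+d\in\cZ_N$, and likewise $z-d\in\cZ_N$. It follows that the derivative of $F_\eps$ at $z$ vanishes along each $D_j$, so $z$ is a critical point of $F_\eps$ on $\cA$.

Let $\cA'\subseteq\cA$ be defined by all the equations of the forms \eqref{forms} which hold at $z$. Since $z\in\cA'$, our choice of $\eps$ forces $\cA'=\cA$. So all these equations hold throughout $\cA$. Strict inequalities between endpoints persist near $z$. Hence at all points of $\cA$ close to $z$ the boxes lie in the cube and the same pairs fail in the same directions. These points belong to $\cZ_N$, which proves the first statement.

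Finally, suppose that $a^j_y>0$ and that there is no $j$-contact $(x,y)$. Then moving $a^j_y$ alone is a displacement in $D_j$. The derivative of $F$ along it has absolute value $\alpha w_y/\ell^j_y\ge\alpha\delta^{t\alpha}>|\eps|$. This is impossible at a critical point of $F_\eps$. $\hfill\dashv$

We now show that $\cA$ has large dimension. If $x<x'$ and $b^j_x=b^j_{x'}$, then $(x,x')$ fails in direction $j$, because $\ell^j_{x'}>0$. It fails in no other direction, and so
\begin{equation}\label{dom}
x<x'\ \text{ and }\ b^j_x=b^j_{x'}\quad\Longrightarrow\quad b^i_x<b^i_{x'}\ \text{ for all }i\ne j .
\end{equation}

Say that $x$ is \emph{bound in direction $j$} if $b^j_x=1$, or if there are $x'$ and $y$ with $x<x'<y$ such that both $(x,y)$ and $(x',y)$ are $j$-contacts. Otherwise $x$ is \emph{free in direction $j$}. The next claim is the combinatorial core of the proof.

\begin{clm}\label{bound}
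Every $x<N$ is bound in at most one direction.
\end{clm}
{\it Proof of Claim \ref{bound}.} If $x$ is bound in direction $j$, then $(x,x')$ fails in direction $j$ for some $x'>x$. If $b^j_x=1$, this is true for every $x'>x$.

Suppose that $x$ is bound in two distinct directions $j$ and $k$. If $b^j_x=1$ or $b^k_x=1$, these remarks give a pair which fails in both directions, a contradiction. So there is $x'>x$ with $b^j_{x'}=b^j_x$ witnessing that $x$ is bound in direction $j$, and there is $x''>x$ with $b^k_{x''}=b^k_x$ witnessing that it is bound in direction $k$. By \eqref{dom} we have $x'\ne x''$, and by symmetry we may assume that $x'<x''$.

By the choice of $x''$ there is a $k$-contact $(x,y)$ with $y>x''>x'$. This contact fails in some direction $i\ne k$. Applying \eqref{dom} to $x$ and $x'$, we obtain
\[
a^i_y<b^i_x\le b^i_{x'}\qquad\text{and}\qquad a^k_y=b^k_x<b^k_{x'} .
\]
So $(x',y)$ fails in both directions $i$ and $k$, a contradiction. $\hfill\dashv$

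\begin{clm}\label{dim}
$\dim D_1+\dots+\dim D_t\ge(t-1)(N-1)$.
\end{clm}
{\it Proof of Claim \ref{dim}.} By Claim \ref{bound}, it suffices to show that $\dim D_j$ is at least the number of indices which are free in direction $j$. If $x$ is bound in direction $j$ and $b^j_x<1$, let $x^+$ be the first index after $x$ with $b^j_{x^+}=b^j_x$. It exists by the definition of being bound.

Choose $d(b_x)$ arbitrarily for every free $x$. Going through the bound indices in decreasing order, put $d(b_x)=0$ if $b^j_x=1$, and $d(b_x)=d(b_{x^+})$ otherwise.

We show that $d(b_x)=d(b_{x'})$ whenever $(x,y)$ and $(x',y)$ are $j$-contacts with $x<x'$. In this situation $x$ is bound, $b^j_x=a^j_y<1$ and $x<x^+\le x'<y$. By \eqref{dom}, the pair $(x^+,y)$ fails in the same direction as $(x,y)$, so it is also a $j$-contact. Induction on $x'-x$ now gives $d(b_x)=d(b_{x^+})=d(b_{x'})$.

We may therefore put $d(a_y)=d(b_x)$ if there is a $j$-contact $(x,y)$, and $d(a_y)=0$ if there is none. The latter case includes all $y$ with $a^j_y=0$. The resulting displacement lies in $D_j$, and its values at the right endpoints of the free indices were arbitrary. $\hfill\dashv$

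It remains to bound the same dimension from above. Equip $\mathbb R^N$ with the inner product $\langle f,g\rangle=\sum_xw_xf(x)g(x)$. With each $d\in D_j$ we associate the vector $f\in\mathbb R^N$ of relative changes of side length,
\[
f(x)=\frac{d(b_x)-d(a_x)}{\ell^j_x}.
\]
Let $V_j$ be the space of vectors arising in this way. By Claim \ref{local}, each $d(a_y)$ is either zero or equal to $d(b_x)$ for some $x<y$. Induction on $y$ then gives
\begin{equation}\label{inj}
|d(a_y)|,\ |d(b_y)|\le\sum_{x\le y}|f(x)|\le N\delta^{-t\alpha/2}\|f\| .
\end{equation}
In particular the map $d\mapsto f$ is injective, so $\dim V_j=\dim D_j$.

Take $d_j\in D_j$ with associated vectors $f_j\in V_j$, and let $d=d_1+\dots+d_t$. For small real $s$,
\[
F_\eps(z+sd)=\sum_{x=1}^Nw_x\prod_{j=1}^t\big(1+sf_j(x)\big)^\alpha+\eps\cdot(z+sd).
\]
By Claim \ref{local} this function has a local maximum at $s=0$. Its second derivative there equals $\alpha^2\|\sum_jf_j\|^2-\alpha\sum_j\|f_j\|^2$, so
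\[
\alpha\,\|f_1+\dots+f_t\|^2\le\|f_1\|^2+\dots+\|f_t\|^2 .
\]
Its first derivative vanishes. Taking all but one of the $d_j$ to be zero, we get $\alpha\langle f_j,\mathbf 1\rangle=-\eps\cdot d_j$, where $\mathbf 1$ is the all-ones vector. Let $e=\mathbf 1/\|\mathbf 1\|$ and note that $\|\mathbf 1\|^2=F(z)>1$. Then \eqref{inj} gives
\[
|\langle f_j,e\rangle|\le C|\eps|\,\|f_j\| ,
\]
where $C$ depends only on $t,N,\alpha$ and $\delta$.

Both assumptions of Lemma \ref{trace} are now verified. Combining it with Claim \ref{dim}, we conclude that
\[
(t-1)(N-1)\le\frac{N-1}{\alpha}+tC^2|\eps|^2 .
\]
Since $N\ge2$ and $1/\alpha<t-1$, this is false once $|\eps|$ is small enough. This contradiction proves Theorem \ref{upper}, and with it Theorems \ref{asym} and \ref{main}. $\hfill\Box$

\section{Arbitrary tournaments}

To prove Theorem \ref{tour} we use an idea from \cite{FSW}: many cyclic triangles produce a long path in three colours, while a tournament with few of them is close to transitive. We need a version in which the second outcome has no backward edges at all.

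\begin{lem}\label{split}
Let $0<\gamma\le1/100$, and let $T$ be a $t$-coloured tournament on $m$ vertices. Then at least one of the following holds.
\begin{itemize}
\item[(i)] There is a directed path of order at least $\gamma^2m/t^3$ which uses at most three colours.
\item[(ii)] There are disjoint vertex sets $A$ and $B$ with $|A|=|B|\ge(1/2-30\gamma)m$ such that every edge between them is directed from $A$ to $B$.
\end{itemize}
\end{lem}
{\bf Proof.} If $\gamma m<1$, a single vertex satisfies (i). So we may assume that $k=\lceil\gamma m\rceil\le2\gamma m$. Call an edge \emph{heavy} if it lies in at least $3k$ cyclic triangles.

{\bf Case 1.} There is a matching of $k$ heavy edges $u_i\to v_i$.

For each $i$ there are at least $k$ vertices $p$ outside the matching with $v_i\to p\to u_i$. At least $k^2/t^3$ of the resulting pairs $(i,p)$ give the same triple of colours on $u_iv_i$, $v_ip$ and $pu_i$. These pairs are the edges of a bipartite graph on at most $m$ vertices. That graph has a subgraph of minimum degree at least $k^2/(t^3m)$, and hence a path of order at least $k^2/(t^3m)\ge\gamma^2m/t^3$. Replacing each index $i$ on the path by $u_i\to v_i$ yields a directed path in $T$ as in (i).

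{\bf Case 2.} There is no such matching.

Deleting the vertices of a maximal matching of heavy edges leaves a set $U$ with $|U|>m-2k$ which spans no heavy edge. Let $d^+$ denote out-degree in $T$. For an edge $u\to v$, let $q(u,v)$ be the number of vertices $p$ with $u\to p\to v$, and let $c(u,v)$ be the number with $v\to p\to u$. Every edge $u\to v$ inside $U$ satisfies
\begin{equation}\label{score}
d^+(u)-d^+(v)=1+q(u,v)-c(u,v)>q(u,v)-3k .
\end{equation}
In particular, if $a,b\in U$ and $d^+(a)\ge d^+(b)+3k$, then $a\to b$.

Among any $24k+3$ vertices of $U$ there is a vertex $u$ with at least $12k+1$ out-neighbours in that set. One of those out-neighbours, say $v$, has at least $6k$ in-neighbours among the others. Then $q(u,v)\ge6k$, so $d^+(u)-d^+(v)>3k$ by \eqref{score}.

Now list $U$ by decreasing out-degree, and let $A$ and $B$ be its first and last $\lfloor(|U|-27k)/2\rfloor$ vertices. At least $27k\ge24k+3$ vertices lie between them, so $d^+(a)>d^+(b)+3k$ for all $a\in A$ and $b\in B$. Thus every edge between $A$ and $B$ is directed towards $B$. Also $|A|=|B|\ge m/2-15k\ge(1/2-30\gamma)m$, as required in (ii). $\hfill\Box$

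{\bf Proof of Theorem \ref{tour}.} Put $\gamma=1/(100\log_2N)$ and apply Lemma \ref{split} repeatedly, starting with the whole vertex set. When (i) holds for a set we keep that set. Otherwise we replace it by $A$ followed by $B$. Each replacement at least halves the size, so every set we keep arises after at most $\log_2N$ replacements. Each replacement retains at least a $(1-60\gamma)$ fraction of the vertices of the set it replaces. The sets we keep therefore have total size at least
\[
(1-60\gamma)^{\log_2N}N\ge0.4N .
\]
All edges between these sets are directed from earlier sets to later ones, and each set contains a path as in (i).

By the pigeonhole principle there is a set $S$ of three colours such that those of the paths which use only colours from $S$ have total order
\[
K\ge\frac{0.4\gamma^2N}{t^6}=\frac{N}{25000\,t^6(\log_2N)^2}.
\]
List these paths in order as $Q_1,\dots,Q_r$, and let $m_x\ge1$ be the order of $Q_x$. For $x<y$ in $[r]$, give the pair $xy$ the colour of the edge from the last vertex of $Q_x$ to the first vertex of $Q_y$. If that colour is in $S$, replace it by an arbitrary colour outside $S$.

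This defines a colouring of the complete graph on $[r]$ with $t'=t-3\ge2$ colours. By Theorem \ref{asym}, for some $j\notin S$ it has a $j$-avoiding monotone path of weight at least
\[
\Big(\sum_xm_x^{\,t'/(t'-1)}\Big)^{1-1/t'}\ge K^{1-1/t'}\ge\frac KN\cdot N^{1-1/t'} .
\]
Concatenating the corresponding paths $Q_x$ gives a $j$-avoiding directed path of this order in the tournament. $\hfill\Box$

\section{Concluding remarks and open problems}

Buci\'c and Khamseh \cite{BK} asked how the answer changes if the path may use only $s$ of the $t$ colours. For monotone paths, Proposition \ref{lower} gives colourings in which every such path has order at most $N^{s/t}$, whenever $N$ is a $t$-th power. If $s$ divides $t$, a path of that order always exists, by grouping the colours and applying the Erd\H{o}s--Szekeres argument. Theorem \ref{main} gives the same conclusion whenever $t-s$ divides $t$, by merging the colours into groups of size $t-s$.

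\begin{qn}
Let $1\le s<t$, where neither $s$ nor $t-s$ divides $t$. How long a monotone path using at most $s$ colours must every $t$-colouring of the complete graph on $[N]$ contain?
\end{qn}

The linear order on the boxes is used in Claim \ref{bound}, and the theorem fails without it. Gowers and Long \cite{GL} constructed sets of about $n^{1.546}$ triples from $[n]$ in which, of any two triples, one is larger than the other in at least two coordinates. Orienting each pair accordingly and colouring it by the remaining coordinate gives $3$-coloured tournaments in which all colour-avoiding paths have order polynomially smaller than $N^{2/3}$. For $t\ge5$, Theorem \ref{tour} and Proposition \ref{lower} place the optimal exponent for tournaments between $1-1/(t-3)$ and $1-1/t$.

\begin{qn}
For $t\ge3$, what is the largest $\beta$ such that every $t$-coloured tournament on $N$ vertices has a directed path of order $N^{\beta-o(1)}$ which misses a colour?
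\end{qn}

\footnotesize
\begin{thebibliography}{9}

\bibitem{BK} M. Buci\'c and A. Khamseh, The $(t-1)$-chromatic Ramsey number for paths, arXiv preprint, 2021.

\bibitem{CFHMSV} D. Conlon, J. Fox, X. He, D. Mubayi, A. Suk and J. Verstra\"ete, Set-coloring Ramsey numbers via codes, arXiv:2206.11371.

\bibitem{EHR} P. Erd\H{o}s, A. Hajnal and R. Rado, Partition relations for cardinal numbers, \emph{Acta Math. Acad. Sci. Hungar.} 16 (1965), 93--196.

\bibitem{ES} P. Erd\H{o}s and G. Szekeres, A combinatorial problem in geometry, \emph{Compositio Math.} 2 (1935), 463--470.

\bibitem{FSW} J. Fox, B. Sudakov and Y. Wigderson, Color-avoiding directed paths in tournaments, preprint.

\bibitem{GL} W. T. Gowers and J. Long, The length of an $s$-increasing sequence of $r$-tuples, \emph{Combin. Probab. Comput.} 30 (2021), 686--721.

\bibitem{Loh} P.-S. Loh, Directed paths: from Ramsey to Ruzsa and Szemer\'edi, arXiv:1505.07312.

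\bibitem{TWY} J. Tidor, V. Y. Wang and B. Yang, 1-color-avoiding paths, special tournaments, and incidence geometry, arXiv:1608.04153.

\bibitem{Wagner} A. Z. Wagner, Large subgraphs in rainbow-triangle free colorings, \emph{J. Graph Theory} 86 (2017), 141--148.

\end{thebibliography}

\end{document}
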